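# Optimal intrinsic freeness and universality for every eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $d\times d$ self-adjoint Gaussian matrix with arbitrary mean and covariance, and let $v^2$ be the norm of the covariance matrix of its entries. We prove that, with high probability, every eigenvalue of $X$ lies within $Cv\sqrt{\log d}$ of the corresponding quantile of the associated free model. This rate is optimal. The case of the extreme eigenvalues answers a question of Bandeira, Boedihardjo and van Handel. We also prove versions for sums of independent random matrices. They give universality of each individual eigenvalue, with errors that depend only logarithmically on the matrix variance.

## 1. Introduction

Let $X$ be a random self-adjoint $d\times d$ matrix with mean $A_0$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. Its covariance can be written as
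$$S(\Gamma):=\mathbb E[(X-A_0)\Gamma(X-A_0)]=\sum_{j\ge1}A_j\Gamma A_j$$
with self-adjoint $A_j$. The *Gaussian model* and the *free model* of $X$ are
$$G=A_0+\sum_j g_jA_j,\qquad X_{\rm free}=A_0\otimes 1+\sum_jA_j\otimes s_j .$$
Here the $g_j$ are independent standard Gaussians, and $(s_j)$ is a free semicircular family with faithful trace $\tau$. The basic parameters are
$$\sigma^2=\|S(1)\|,\qquad v^2=\|\mathrm{Cov}(X)\|=\Big\|\sum_j \mathrm{vec}(A_j)\,\mathrm{vec}(A_j)^*\Big\|.$$
A Wigner matrix with $\sigma=1$ has $v\asymp d^{-1/2}$. By an *independent sum* we mean $X=A_0+\sum_{i=1}^nY_i$, where the $Y_i$ are independent, centered and self-adjoint, with $\|Y_i\|\le R$.

The problem is to determine how close the spectra of $X$, $G$ and $X_{\rm free}$ are, with no structural assumptions.

### Previous results

Write $d_H$ for the Hausdorff distance. The bounds on $d_H$ below hold with high probability.

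* Bandeira, Boedihardjo and van Handel [BBvH], and Bandeira, Cipolloni, Schröder and van Handel [BCSvH], proved
$$d_H(\operatorname{sp}G,\operatorname{sp}X_{\rm free})\lesssim\sqrt{v\sigma}\,(\log d)^{3/4}.$$
* It was asked in [BBvH] whether
$$\mathbb E\|G\|\le\|X_{\rm free}\|+Cv\sqrt{\log d}.\tag{1.1}$$
The best result I know is due to Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [BKNPW]. For centered $G$ they prove (1.1) with the extra term $C\sigma^{1/3}(v^2\log d)^{1/3}$.
* For independent sums, Brailovskaya and van Handel [BvH] proved
$$d_H(\operatorname{sp}X,\operatorname{sp}G)\lesssim\sigma_*\sqrt{\log d}+R^{1/3}\sigma^{2/3}(\log d)^{2/3}+R\log d,$$
where $\sigma_*^2\le v^2$ is the weak variance. Tropp [T1] gave a more elementary approach to their theorems. For the upper bound on $\lambda_1$, he improved the middle term to $(R\,\mathbb E\lambda_1(G-A_0)\log d)^{1/2}$ in [T2].

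Each of these errors contains a power of the scale of the whole matrix, and none of the results locates an individual eigenvalue in the bulk. Rigidity of individual eigenvalues is known, on much finer scales, under mean-field hypotheses [AEK, AEKS].

### New results

Let $\mu$ be the spectral distribution of $X_{\rm free}$ with respect to $d^{-1}\operatorname{Tr}\otimes\tau$. Put
$$N(x)=d\,\mu((x,\infty)),\qquad \gamma(u)=\inf\{x:N(x)\le u\},$$
$$\mathsf W(X)=\max_{1\le k\le d}\ \sup_{k-1<u<k}|\lambda_k(X)-\gamma(u)|.$$
Thus $\mathsf W(X)$ is the $\infty$-Wasserstein distance between $\mu$ and the empirical spectral distribution of $X$. It dominates $d_H(\operatorname{sp}X,\operatorname{sp}X_{\rm free})$.

Throughout, $C$ and $c$ denote positive universal constants, and $t\ge1+\log d$.

**Theorem 1.** *Every self-adjoint Gaussian matrix satisfies*
$$\mathbb P\big(\mathsf W(G)>Cv\sqrt t\big)\le e^{-t}.$$

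In particular, for $d\ge2$,
$$\big|\,\mathbb E\|G\|-\|X_{\rm free}\|\,\big|\le Cv\sqrt{\log d}.$$
This proves (1.1), in two-sided form and for arbitrary mean. Singular values of rectangular matrices follow by self-adjoint dilation. The rate is attained by a diagonal matrix with i.i.d. entries.

**Theorem 2.** *Let $X$ be an independent sum, and let $\hat v^2$ be the norm of the random Gram matrix $[\operatorname{Tr}Y_iY_j]_{i,j\le n}$. Put $\varepsilon=\max(R,\|\hat v\|_{L^{2t}})\sqrt t$. Then*
$$\mathbb P\Big(\mathsf W(X)>C\varepsilon\sqrt{\log(e+\sigma/\varepsilon)}\Big)\le e^{-t}.$$

Since $v^2\le\mathbb E\hat v^2$, Theorems 1 and 2 give universality of every eigenvalue. With probability at least $1-2e^{-t}$,
$$\max_k|\lambda_k(X)-\lambda_k(G)|\le C\varepsilon\sqrt{\log(e+\sigma/\varepsilon)}.$$
The parameter $\varepsilon$ is easy to estimate.

* If $Y_i=\xi_iA_i$ with $\mathbb E\xi_i^2=1$ and $|\xi_i|\le K$, then $\varepsilon\le Kv\sqrt t$.
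* If $\|Y_i\|_F\le R_F$ (Frobenius norm), then $\varepsilon\le C(v\sqrt t+R_Ft)$ by the matrix Chernoff inequality.
* If $X-A_0$ has independent entries bounded by $K$, then $\varepsilon\le K\sqrt{2t}$, for any mean and variance profile.

In the last case $\mathsf W(X)=o(\sigma)$ once $\sigma^2/K^2\gg\log d$. The Hausdorff bound of [BvH] needs $\sigma^2/K^2\gg(\log d)^4$. For $\sigma=1$ and $K=d^{-1/2}$, the rate improves from $d^{-1/6}$ to $d^{-1/2}$, up to logarithms.

For summands of high rank, such as random permutation matrices, $\hat v$ can be large. The next theorem uses only the operator norm of the summands.

**Theorem 3.** *Let $X$ be an independent sum, and put $\varepsilon=v\sqrt t+Rt$. With probability at least $1-e^{-t}$, every real $x$ with*
$$\operatorname{dist}(x,\operatorname{sp}X_{\rm free})>C\varepsilon\log(e+\sigma/\varepsilon)$$
*lies outside $\operatorname{sp}X$, and $X$ has exactly $N(x)$ eigenvalues above $x$.*

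**Scope.** I do not know whether the factors involving $\log(e+\sigma/\varepsilon)$ are necessary. Theorem 3 does not assert the reverse spectral inclusion. All comparisons here pass through $X_{\rm free}$, so they do not replace [BvH, T1, T2] when $v$ is comparable to $\sigma$ or larger.

### Method

We replace free variance by classical randomness in small steps and follow a potential. This strategy goes back to the interpolation of [BBvH]; see also [WLZ]. Kathuria [K] uses it in discrepancy theory, with a potential built from Lehner's formula [L] for the largest eigenvalue.

Interior eigenvalues lack the convexity behind Lehner's formula. We instead minimize a penalized counting function over a matrix-valued spectral parameter. The first-order condition at the minimizer gives a Ward inequality. The counting function is the imaginary part of a holomorphic function, so the second-order condition bounds its Hessian *from above* in imaginary directions. That bound replaces the stability analysis of the Dyson equation.

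Theorem 3 has a separate proof, in Section 5.

## 2. Preliminaries

We assume $v>0$. Let $\mathbb H_d$ be the space of self-adjoint matrices, and write $\Gamma=\operatorname{Re}\Gamma+i\operatorname{Im}\Gamma$ with both parts in $\mathbb H_d$.

A *covariance map* is a map $S(\Gamma)=\sum A_j\Gamma A_j$ with $A_j\in\mathbb H_d$. It is completely positive and symmetric for the bilinear form $\operatorname{Tr}(\Gamma\Gamma')$. Define $\sigma(S)$ and $v(S)$ as above, and put $\Xi_S=\sum A_j\otimes s_j$. We use the standard bounds
$$\|\Xi_S\|\le2\sigma(S),\qquad\sigma(S)^2\le d\,v(S)^2,\qquad\Big\|\sum c_jA_j\Big\|_F^2\le v(S)^2\sum|c_j|^2 .$$

We also use the matrix Chernoff inequality [T3, Ch. 5]. If $0\le Q_i\le L$ are independent $d\times d$ matrices with $\|\sum\mathbb EQ_i\|\le m$, then for $s>0$,
$$\mathbb E\exp\Big(s\Big\|\sum Q_i\Big\|/L\Big)\le d\exp\big((e^s-1)m/L\big).$$

The next lemma is a variant of estimates in [BBvH, BKNPW].

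**Lemma 4.** *Let $S,S'$ be covariance maps with coefficients $A_j,B_i$. For any matrix $\Gamma$ and vectors $\psi_j$,*
$$\sum_i\Big\|\sum_jA_j\Gamma B_i\psi_j\Big\|^2\le v(S)^2v(S')^2\|\Gamma\|^2\sum_j\|\psi_j\|^2 .$$

*Proof.* We have $\sum_i\mathrm{vec}(B_i)\mathrm{vec}(B_i)^*\le v(S')^2$. So, at the cost of a factor $v(S')^2$, we may replace $(B_i)$ by the matrix units $(e_ae_b^*)$. The sum then becomes $\sum_b\|\sum_j\psi_j(b)A_j\Gamma\|_F^2$, which is at most $v(S)^2\|\Gamma\|^2\sum_j\|\psi_j\|^2$. ∎

The same proof applies with integrals in place of sums.

### The Dyson equation

Let $\mathcal E=\mathrm{id}\otimes\tau$. For a matrix $\zeta$ with $\operatorname{Im}\zeta>0$, define
$$M=\mathcal E(\zeta-\Xi_S)^{-1},\qquad\mathcal K(\Gamma)=\mathcal E\big[(\zeta-\Xi_S)^{-1}\Gamma(\zeta-\Xi_S)^{-1}\big],$$
$$F(\zeta,S)=(\operatorname{Tr}\otimes\tau)\log(\zeta-\Xi_S).$$
By [HT, HRS], $M$ is the unique solution with $\operatorname{Im}M<0$ of
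$$M^{-1}=\zeta-S(M).\tag{2.1}$$

The map $\mathcal K$ is symmetric for $\operatorname{Tr}(\Gamma\Gamma')$. Put $\mathcal M(\Gamma)=M\Gamma M$. Differentiating (2.1) in $\zeta$ gives $(1-\mathcal MS)\mathcal K=\mathcal M$. Hence $1-\mathcal MS$ is invertible, and
$$\mathcal K\big(\Gamma-S(M\Gamma M)\big)=M\Gamma M.\tag{2.2}$$
By the implicit function theorem, $M$ is smooth in $(\zeta,S)$. Along any path,
$$\dot M=-\mathcal K\big(\dot\zeta-\dot S(M)\big),\qquad\dot{\mathcal K}=(1+\mathcal KS)\dot{\mathcal M}(1+S\mathcal K)+\mathcal K\dot S\mathcal K.$$
If $\operatorname{Im}\zeta=\delta>0$, then $\|M\|\le\delta^{-1}$ and $\|\mathcal K\|\le\delta^{-2}$. So for fixed $\delta$ and bounded $S$, every derivative of $M$ is bounded uniformly in $\operatorname{Re}\zeta$.

Next,
$$F=\operatorname{Tr}\log M^{-1}+\operatorname{Tr}\zeta M-\tfrac12\operatorname{Tr}MS(M)-d.\tag{2.3}$$
Indeed, the right side is stationary in $M$ by (2.1). Both sides therefore have $\zeta$-gradient $M$, and their difference vanishes as $\zeta=iy\to i\infty$. Consequently, along a path with $\ddot\zeta=0$,
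$$\dot F=\operatorname{Tr}M\dot\zeta-\tfrac12\operatorname{Tr}M\dot S(M),\qquad\ddot F=-\operatorname{Tr}\Gamma\mathcal K(\Gamma)-\tfrac12\operatorname{Tr}M\ddot S(M),\tag{2.4}$$
where $\Gamma=\dot\zeta-\dot S(M)$.

Take $\zeta=x+i\delta-A_0$ in (2.3), with $x\notin\operatorname{sp}X_{\rm free}$, and let $\delta\downarrow0$. Then $M$ tends to an invertible self-adjoint matrix. Taking imaginary parts recovers the band mass formula (cf. [AEKS]):
$$N(x)=\text{the number of negative eigenvalues of }\mathcal E(x-X_{\rm free})^{-1}.\tag{2.5}$$

### Regularity of the quantiles

The use of a Haagerup inequality in the next lemma follows [BC, BCSvH].

**Lemma 5.** *Let $\alpha=cd^{-3}$ with $c$ small enough, and let $x_k=\gamma(k-\alpha)$. Then $N(x_k)\le k-\alpha$, and*
$$x_k\le\inf_{u<k}\gamma(u)+Cv\sqrt{1+\log d}.$$

*Proof.* The first claim is right-continuity of $N$. For the second, we first bound $\mu$ from below near a point $x\in\operatorname{sp}X_{\rm free}$.

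Let $f(y)=e^{-(y-x)^2/2v^2}=\mathbb Ee^{ig(y-x)/v}$, with $g$ standard Gaussian. Expand $e^{isX_{\rm free}}$ in its Dyson series in $\Xi_S$ and keep the degrees below $2l$. The error is at most $(2\sigma s)^{2l}/(2l)!$. Take $l=15d$. Since $\sigma^2\le dv^2$, the operator $f(X_{\rm free})$ is within $(2d)^l/l!\le e^{-l}$ of a matrix polynomial $Q$ in the $s_j$ of degree less than $2l$.

Bożejko's inequality [Bo] states that $\|q\|\le(j+1)\|q\|_{L^2(\tau)}$ for $q$ in the $j$th semicircular chaos. Applied to the entries of $Q$, it gives $\|Q\|^2\le(2l)^3(\operatorname{Tr}\otimes\tau)(Q^*Q)$. As $\|f(X_{\rm free})\|=1$, we obtain
$$1-e^{-l}\le\sqrt{d(2l)^3}\,\big(\|f\|_{L^2(\mu)}+e^{-l}\big).$$
Thus $\|f\|_{L^2(\mu)}\ge1/(200d^2)$. It follows that $d\,\mu([x-r,x+r])>\alpha$ for $r=Cv\sqrt{1+\log d}$.

Now let $y=\inf_{u<k}\gamma(u)$. On $(y,x_k)$ we have $k-\alpha<N<k$. By (2.5), this interval lies in the spectrum. Its mass is at most $\alpha/d$, so its length is at most $2r$. ∎

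## 3. A potential for the $k$th eigenvalue

Fix $k$, a number $u\in(0,k)$, and $\theta,\delta>0$. The function $\phi(y)=\pi^{-1}\arg(y+i\delta)$ decreases from $1$ to $0$. For $\zeta\in\mathbb H_d$, define the smoothed counting function
$$\nu(\zeta,S)=\pi^{-1}\operatorname{Im}F(\zeta+i\delta,S)=(\operatorname{Tr}\otimes\tau)\,\phi(\zeta-\Xi_S).$$
For $\eta\ge0$, put $\tilde S=S+\eta^2\mathrm{id}$. This corresponds to adding $\eta\,1\otimes s_0$ to $\Xi_S$, where $s_0$ is a further free semicircular variable. For $B\in\mathbb H_d$, the potential is
$$\Psi_\eta(B,S)=\inf\left\{\frac{\operatorname{Tr}e^{\theta(B+\zeta)}}{u-\nu(\zeta,\tilde S)}:\ \zeta\in\mathbb H_d,\ \nu(\zeta,\tilde S)<u\right\}.$$

Choose $r_\delta>0$ with $k\phi(-r_\delta)\ge u$ and $r_\delta\to0$ as $\delta\to0$. Then
$$\Psi_{\eta'}(B,S)\le e^{2\theta|\eta-\eta'|}\Psi_\eta(B,S),\tag{3.1}$$
$$\Psi_\eta(B,S)\ge d^{-1}\exp\big(\theta(\lambda_k(B)-2\sigma(S)-2\eta-r_\delta)\big),\tag{3.2}$$
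$$\limsup_{\delta\to0}\Psi_0(A_0,S)\le\frac{d\,e^{\theta x}}{u-N(x)}\qquad\text{if }N(x)<u.\tag{3.3}$$

For (3.1), shift $\zeta$ by $2|\eta-\eta'|$ and use that the trace of a decreasing function is decreasing in the operator order.

For (3.2), an admissible $\zeta$ satisfies $\operatorname{Tr}\phi(\zeta+2\sigma(S)+2\eta)<u$. So $\zeta+2\sigma(S)+2\eta+r_\delta$ is positive on a subspace of codimension less than $k$. That subspace meets the span of the top $k$ eigenvectors of $B$, which bounds the numerator from below. The denominator is at most $d$.

For (3.3), take $\zeta=x'-A_0$ with $x'>x$, and let $x'\downarrow x$.

### One step

Let $\eta>0$ with $\eta\ge v(S)$. Let $A$ be a bounded centered random element of $\mathbb H_d$ with $\mathbb E[A\Gamma A]=S(\Gamma)$. We pair it with a centered random map $D$ in one of two ways:

* **(a)** $D=0$.
* **(b)** $A=\sum_iy_i$ and $D(\Gamma)=\sum_iy_i\Gamma y_i-S(\Gamma)$, where the $y_i\in\mathbb H_d$ are independent and centered, with $\|y_i\|\le\eta$.

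In both cases $S_h=(1-h^2)S+h(1-h)D$ is a covariance map for $0\le h\le1$.

**Proposition 6.** *As $h\downarrow0$,*
$$\mathbb E\,\Psi_\eta(B+hA,S_h)\le\Psi_\eta(B,S)\exp\big(h^2(\theta\eta+23\theta^2\eta^2)+O(h^3)\big).$$
*For fixed $d,k,u,\theta,\delta$, the remainder is uniform when $B,\eta,A,D$ range over bounded sets.*

*Proof.* Write $\Psi=\Psi_\eta(B,S)$, $H=B+\zeta$, $p(\zeta)=\operatorname{Tr}e^{\theta H}$ and $\nu(\zeta)=\nu(\zeta,\tilde S)$. Let $Z$ and $\mathcal K$ be the objects $M$ and $\mathcal K$ of Section 2 at $(\zeta+i\delta,\tilde S)$, and put $V=-\operatorname{Im}Z$.

**Step 1: the minimizer.** The function $\mathcal L=p+\Psi\nu$ has infimum $\Psi u$ on $\mathbb H_d$. Its gradient is $\theta e^{\theta H}-\Psi V/\pi$.

The infimum is attained. Indeed, $H$ is bounded above on sublevel sets. Also, since inversion reverses the operator order,
$$V=\delta\,\mathcal E\big[(\delta^2+(\zeta-\Xi_{\tilde S})^2)^{-1}\big]\ge c'(1+H^2)^{-1}$$
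for some $c'>0$ independent of $\zeta$. So for large $K$, raising the eigenvalues of $H$ below $-K$ up to $-K$ decreases $\mathcal L$. We may therefore minimize over a compact set.

Fix a minimizer $\zeta$. Put $g=u-\nu(\zeta)=p/\Psi>0$, and define
$$\rho=e^{\theta H}/p,\qquad\|\Gamma\|_\rho^2=\operatorname{Tr}\rho\,\Gamma^*\Gamma .$$
The first-order condition is
$$V=\pi\theta g\rho.\tag{3.4}$$
For $\Gamma\in\mathbb H_d$ we have $\nabla^2p[\Gamma,\Gamma]\le\theta^2p\|\Gamma\|_\rho^2$, because the logarithmic mean is at most the arithmetic mean. By (2.4), the second-order condition therefore gives
$$\operatorname{Im}\operatorname{Tr}\Gamma\mathcal K(\Gamma)\le\pi\theta^2g\|\Gamma\|_\rho^2\qquad(\Gamma\in\mathbb H_d).\tag{3.5}$$

**Step 2: Ward inequalities.** By (2.1), $\operatorname{Im}Z^{-1}=\delta+\tilde S(V)$. Also $V=Z(\operatorname{Im}Z^{-1})Z^*=Z^*(\operatorname{Im}Z^{-1})Z$. With (3.4), this gives $Z\tilde S(\rho)Z^*\le\rho$. Hence
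$$\operatorname{Tr}\rho\,S(Z^*Z)\le1,\qquad\eta^2Z\rho Z^*\le\rho,\tag{3.6}$$
and the same holds with $Z$ and $Z^*$ interchanged. Moreover,
$$\|Z\|\le1/\eta.\tag{3.7}$$
To see this, note that $Z^{-1}=\zeta'-\eta^2Z$, where $\zeta'=\zeta+i\delta-S(Z)$ has positive imaginary part. By uniqueness in (2.1), $Z=m(\zeta')$, where $m$ is the Cauchy transform of the semicircle law of variance $\eta^2$. We have $|m|\le1/\eta$ on the upper half-plane. Von Neumann's inequality, applied to the Cayley transform of $\zeta'$, gives (3.7).

**Step 3: a small residual.** Put
$$J=ZAZ,\qquad w=\tilde S(J)+D(Z)=w_1+iw_2,\qquad w_1,w_2\in\mathbb H_d.$$
Apply Lemma 4 with $\psi_j$ running through the columns of $ZA_j\rho^{1/2}$. With (3.6) and (3.7), it gives
$$\mathbb E\|S(J)\|_\rho^2\le v(S)^4\|Z\|^2\operatorname{Tr}\rho\,S(Z^*Z)\le\eta^2.$$
By (3.6) again,
$$\mathbb E\|\eta^2J\|_\rho^2=\eta^4\operatorname{Tr}\big(Z\rho Z^*S(Z^*Z)\big)\le\eta^2.$$
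In case (b), independence gives
$$\mathbb E\|D(Z)\|_\rho^2\le\sum_i\mathbb E\|y_iZy_i\|_\rho^2\le\eta^2\operatorname{Tr}\rho\,S(Z^*Z)\le\eta^2.$$
So $\mathbb E\|w\|_\rho^2\le9\eta^2$. Replacing $Z$ by $Z^*$ gives the same bound for $w^*$. Therefore
$$\mathbb E\big(\|w_1\|_\rho^2+\|w_2\|_\rho^2\big)\le9\eta^2.\tag{3.8}$$

**Step 4: the competitor.** Put $\zeta_h=\zeta+h(w_1-A)\in\mathbb H_d$, and
$$p_h=\operatorname{Tr}e^{\theta(H+hw_1)},\qquad\nu_h=\nu(\zeta_h,S_h+\eta^2\mathrm{id}),\qquad f_h=\frac{p_h}{u-\nu_h}.$$
For small $h$ we have $\Psi_\eta(B+hA,S_h)\le f_h$, and $f_0=\Psi$. Dots now denote derivatives at $h=0$.

By (2.4) and (3.4),
$$\dot p/p=\theta\operatorname{Tr}\rho w_1,\qquad\dot\nu/g=\theta\big(\operatorname{Tr}\rho A-\operatorname{Re}\operatorname{Tr}\rho\tilde S(J)\big).$$
Both are centered. Since $\mathbb E(\operatorname{Tr}\rho A)^2\le v(S)^2\|\rho\|_F^2\le\eta^2$, Step 3 shows that both have $L^2$ norm at most $3\theta\eta$. Also $\ddot p/p\le\theta^2\|w_1\|_\rho^2$.

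It remains to bound $\ddot\nu$. By (2.4),
$$\ddot F=-\operatorname{Tr}\Gamma\mathcal K(\Gamma)+\operatorname{Tr}Z(S+D)(Z),$$
where
$$\Gamma=w_1-A-D(Z)=-\big(A-\tilde S(J)\big)-iw_2 .$$
By (2.2), $\mathcal K(A-\tilde S(J))=J$. Also $2iw_2=\tilde S(J)-\tilde S(J^*)-2iD(V)$. Using the symmetry of $\mathcal K$ and $D$, we get
$$\begin{aligned}\operatorname{Tr}\Gamma\mathcal K(\Gamma)&=\operatorname{Tr}\big[\big(A-\tilde S(J)+2iw_2\big)J\big]-\operatorname{Tr}w_2\mathcal K(w_2)\\&=\operatorname{Tr}AJ-\operatorname{Tr}\tilde S(J^*)J-2i\operatorname{Tr}VD(J)-\operatorname{Tr}w_2\mathcal K(w_2).\end{aligned}$$
We treat the four terms in turn.

1. The first has expectation $\operatorname{Tr}ZS(Z)$. In $\mathbb E\ddot F$ it cancels against $\mathbb E\operatorname{Tr}Z(S+D)(Z)$.
2. The second is real, so it does not contribute to $\ddot\nu=\pi^{-1}\operatorname{Im}\ddot F$.
3. The third vanishes in case (a). In case (b), independence, Cauchy–Schwarz and (3.6) give
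$$|\mathbb E\operatorname{Tr}\rho D(J)|=\Big|\sum_i\mathbb E\operatorname{Tr}\rho\,y_iZy_iZy_i\Big|\le\eta\sum_i\mathbb E\|Z^*y_i\|_\rho\|Zy_i\|_\rho\le\eta.$$
4. The fourth contributes $\operatorname{Im}\operatorname{Tr}w_2\mathcal K(w_2)$ to $\operatorname{Im}\ddot F$, and (3.5) bounds this from above.

Therefore $\mathbb E\ddot\nu/g\le2\theta\eta+\theta^2\mathbb E\|w_2\|_\rho^2$. We conclude that $\mathbb E\dot f=0$ and, by (3.8),
$$\frac{\mathbb E\ddot f}{\Psi}=\mathbb E\left[\frac{\ddot p}p+\frac{\ddot\nu}g+2\frac{\dot\nu}g\Big(\frac{\dot p}p+\frac{\dot\nu}g\Big)\right]\le2\theta\eta+45\theta^2\eta^2 .$$

**Step 5: the remainder.** On bounded sets of data, $\Psi$ is bounded above: take $\zeta$ to be a large multiple of the identity. The proof of (3.2) bounds $p$ from below. Hence $g=p/\Psi$ is bounded below, and $p\le u\Psi$ is bounded above. Since $\|Z\|\le1/\delta$, the matrix $w$ is bounded. The derivatives of $\nu$ are bounded by Section 2. So the third derivative of $f_h$ is uniformly bounded for small $h$, and Taylor's formula completes the proof. ∎

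## 4. Proofs of Theorems 1 and 2

It suffices to bound $\lambda_k-x_k$ from above for every $k$. Lemma 5 then bounds $\lambda_k-\gamma(u)$ for $u\in(k-1,k)$. The opposite bound follows by passing to $-X$, whose quantile at a non-integer $u$ is $-\gamma(d-u)$ by (2.5).

In both proofs we take $\bar m=\lceil T/h^2\rceil$ steps of size $h$.

### Proof of Theorem 1

Let $\epsilon_{mj}$ be independent random signs. Put $a_m=(1-h^2)^{m/2}$ and
$$B_0=A_0,\qquad B_{m+1}=B_m+ha_m\sum_j\epsilon_{mj}A_j,\qquad S^{(m)}=a_m^2S,\qquad\eta_m=a_mv .$$
These are steps of type (a). We have $\sum_mh^2\eta_m^2\le v^2$ and $\sum_mh^2\eta_m\le2v$.

Let $\mathcal G$ be the event that $\|B_m\|\le K$ for all $m<\bar m$. By Doob's inequality, $\mathbb P(\mathcal G^c)\to0$ as $K\to\infty$, uniformly in $h$.

Apply Proposition 6 at each step for as long as $\|B_m\|\le K$. Use (3.1) to pass from $0$ to $\eta_0$, and from $\eta_m$ to $\eta_{m+1}$. This gives
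$$\mathbb E\big[\Psi_{\eta_{\bar m}}(B_{\bar m},S^{(\bar m)})1_{\mathcal G}\big]\le\Psi_0(A_0,S)\exp\big(6\theta v+23\theta^2v^2+O(h)\big).$$
By (3.2) and Markov's inequality, $\mathbb P(\lambda_k(B_{\bar m})>y)$ is at most
$$\mathbb P(\mathcal G^c)+d\,\Psi_0(A_0,S)\exp\Big(\theta\big(6v+2e^{-T/2}(\sigma+v)+r_\delta-y\big)+23\theta^2v^2+O(h)\Big).$$

As $h\to0$, $B_{\bar m}$ converges in law to $A_0+\sqrt{1-e^{-T}}\,(G-A_0)$. Let $h\to0$, $K\to\infty$, $T\to\infty$, $\delta\to0$ and $u\uparrow k$, in this order. Using (3.3) and optimizing over $\theta$, we obtain
$$\mathbb P\big(\lambda_k(G)>x+6v+s\big)\le\frac{d^2}{k-N(x)}\,e^{-s^2/(92v^2)}\qquad\text{if }N(x)<k,\ s>0.\tag{4.1}$$
Take $x=x_k$ and $s=Cv\sqrt t$. A union bound over $k$ and the two signs finishes the proof. ∎

Inequality (1.1) needs only (4.1) for $\pm G$, with $k=1$ and $x$ the upper edge of the free spectrum.

### Proof of Theorem 2

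Put $\eta=e^5\max(R,\|\hat v\|_{L^{2t}})$ and $T=2\log(e+\sigma/\varepsilon)$. Since $\sigma\le\sqrt d\,v\le\sqrt d\,\varepsilon$, we have $2\le T\le Ct$.

**Revealing the summands.** We use a Moran-type resampling chain. Let $\omega_i^0$ be the law of $Y_i$. Given $\omega_i^m$, draw $\xi_i\sim\omega_i^m$ and set
$$\omega_i^{m+1}=(1-h)\omega_i^m+h\delta_{\xi_i}.$$
After $\bar m$ steps, draw $Y_i$ and $Y_i'$ independently from $\omega_i^{\bar m}$. Do all this independently for different $i$, and let $\mathcal F_m$ be the history of the first $m$ steps.

Each $\omega_i^m$ is a martingale. So $(Y_i)$ has its original law, and its conditional law given $\mathcal F_m$ is $\bigotimes_i\omega_i^m$.

Let $B_m$ and $S^{(m)}$ be the conditional mean and covariance map of $X$ given $\mathcal F_m$. Let $y_i$ be $\xi_i$ minus the mean of $\omega_i^m$, so that $\|y_i\|\le2R\le\eta$. Then
$$B_{m+1}=B_m+h\sum_iy_i,\qquad S^{(m+1)}(\Gamma)=(1-h)S^{(m)}(\Gamma)+h(1-h)\sum_iy_i\Gamma y_i .$$
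This is a step of type (b), provided $v(S^{(m)})\le\eta$.

Since $\hat v^2=\|\sum_i\mathrm{vec}(Y_i)\mathrm{vec}(Y_i)^*\|$, we have $v(S^{(m)})^2\le\mathbb E[\hat v^2\mid\mathcal F_m]$. By Doob's inequality, the event $\mathcal G=\{\max_mv(S^{(m)})\le\eta\}$ has probability at least $1-e^{-10t}$. Applying Proposition 6 until this bound first fails, and using (3.1), we get
$$\mathbb E\big[\Psi_\eta(B_{\bar m},S^{(\bar m)})1_{\mathcal G}\big]\le\Psi_0(A_0,S)\exp\big(2\theta\eta+T(\theta\eta+23\theta^2\eta^2)+O(h)\big).$$

Take $u=k-\alpha/2$ and $\theta=\eta^{-1}\sqrt{t/T}$. Choose $\delta$, and then $h$, small enough. By (3.2), (3.3) and Markov's inequality, with probability at least $1-2e^{-10t}$,
$$\lambda_k(B_{\bar m})\le x_k+2\sigma(S^{(\bar m)})+C\eta\sqrt{tT}.\tag{4.2}$$

**The unrevealed part.** The matrices $\Delta_i=Y_i-Y_i'$ are independent and symmetrically distributed, with $\|\Delta_i\|\le2R$. Moreover,
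$$\sum_i\mathbb E\Delta_i^2=2(1-h^2)^{\bar m}S(1)\le2e^{-T}\sigma^2\le2\varepsilon^2 .$$
Put $\hat\sigma^2=\|\sum_i\Delta_i^2\|$. The matrix Chernoff inequality gives $\|\hat\sigma\|_{L^{2t}}\le C\varepsilon$. Since $\sigma(S^{(\bar m)})^2\le\mathbb E[\hat\sigma^2\mid\mathcal F_{\bar m}]$, the same bound holds for $\sigma(S^{(\bar m)})$.

By Jensen's inequality and symmetry,
$$\big\|\,\|X-B_{\bar m}\|\,\big\|_{L^{2t}}\le\sqrt{\pi/2}\ \Big\|\,\big\|\textstyle\sum_ig_i\Delta_i\big\|\,\Big\|_{L^{2t}}.$$
Conditionally on $(Y_i,Y_i')$, the Gaussian matrix on the right has parameters $\sigma=\hat\sigma$ and $v\le\hat v(Y)+\hat v(Y')$. By Theorem 1, the right side is at most $C(\|\hat\sigma\|_{L^{2t}}+\sqrt t\,\|\hat v\|_{L^{2t}})\le C\varepsilon$.

Hence $\|X-B_{\bar m}\|+2\sigma(S^{(\bar m)})\le C\varepsilon$ with probability at least $1-e^{-10t}$. With (4.2), this gives $\lambda_k(X)\le x_k+C\varepsilon\sqrt T$ with probability at least $1-3e^{-10t}$. A union bound finishes the proof. ∎

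## 5. Proof of Theorem 3

In this section $\varepsilon=v\sqrt t+Rt$ and $r=C_0\varepsilon$, where $C_0$ is a large universal constant. We reveal the summands in $O(\log(e+\sigma/\varepsilon))$ batches and show that each batch shrinks a spectral gap by $O(\varepsilon)$.

### A certificate for a gap

**Lemma 7.** *Let $P\le Q$ in $\mathbb H_d$ be invertible, each with $\kappa$ negative eigenvalues. Suppose that $a<b$ and*
$$B+P+S(P^{-1})\le a,\qquad B+Q+S(Q^{-1})\ge b.$$
*Then $B+\Xi_S$ has no spectrum in $(a,b)$, and its counting function equals $\kappa$ there.*

*Proof.* Every matrix in the order interval $[P,Q]$ is invertible, with the same inertia. Differentiating along segments shows that inversion reverses order on $[P,Q]$.

Fix $x\in(a,b)$. The map $\Theta(T)=x-B-S(T^{-1})$ satisfies
$$P<\Theta(P)\le\Theta(T)\le\Theta(Q)<Q\qquad(T\in[P,Q]).$$
By Brouwer's theorem it has a fixed point $T$. Put $Z=T^{-1}$.

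Write $E:E'=(E^{-1}+E'^{-1})^{-1}$ for the parallel sum, and let $K=(T-P):(Q-T)$. The identities
$$(P^{-1}-Z)^{-1}=T(T-P)^{-1}T-T,\qquad(Z-Q^{-1})^{-1}=T(Q-T)^{-1}T+T$$
show that $ZKZ=(P^{-1}-Z):(Z-Q^{-1})$. For some $\beta<1$ we have
$$S(P^{-1}-Z)\le\beta(T-P),\qquad S(Z-Q^{-1})\le\beta(Q-T).$$
The parallel sum $E:E'$ is the largest $H$ with $\left(\begin{smallmatrix}H&H\\H&H\end{smallmatrix}\right)\le E\oplus E'$. Complete positivity of $S$ therefore gives $S(ZKZ)\le\beta K$.

Realize $s_j=\ell_j+\ell_j^*$ on the full Fock space, and put $L=\sum A_j\otimes\ell_j$. Then $L^*\Gamma L=S(\Gamma)$, so $(ZL)^*K(ZL)\le\beta K$. Thus $ZL$ has spectral radius less than $1$, and
$$x-B-\Xi_S=(1-L^*Z)\,T\,(1-ZL)$$
is invertible. The vacuum expectation of its inverse is $Z$. Now apply (2.5). ∎

### A small batch

The next proof splits multiplication operators into creation and annihilation parts, as in [BKNPW, H].

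**Lemma 8.** *Let $Y=\sum Y_i$ be a centered independent sum with $\|Y_i\|\le R$ and covariance map $S'$. Let $S''$ be another covariance map, and suppose $v(S'),v(S'')\le v$. Let $Z\in\mathbb H_d$ be invertible, with*
$$\|Z\|\le1/r,\qquad\|S'(Z^2)\|\le10^{-2},\qquad\|S''(Z^2)\|\le10^{-2}.$$
*With probability at least $1-e^{-20t}$, the matrix $P=Z^{-1}+S'(Z)-Y$ has the same inertia as $Z$, and $S''(P^{-1})\le S''(Z)+r$.*

*Proof.* Write $S''(\Gamma)=\sum_{j=1}^mA_j\Gamma A_j$ with $1\le m\le d^2$, and let $\mathsf Ax=\sum_jA_jx\otimes e_j$. On $\mathcal V=\mathbb C^d\oplus(\mathbb C^d\otimes\mathbb C^m)$, define
$$\mathbf Z=r^{-1}\oplus(Z\otimes1),\qquad\mathbf D=S''(Z)\oplus(S'(Z)\otimes1),\qquad\mathbf Y=\begin{pmatrix}0&\mathsf A^*\\\mathsf A&Y\otimes1\end{pmatrix},$$
and $\mathbf P(s)=\mathbf Z^{-1}-s\mathbf Y+s^2\mathbf D$.

We claim that, with probability at least $1-e^{-20t}/2$, the matrix $\mathbf P(s)$ is invertible for all $s\in[0,1]$. On that event $\mathbf P(1)$ has the inertia of $\mathbf Z$.

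The claim implies the lemma. Applied with $S''=0$, it shows that $P$ has the inertia of $Z$. Applied with $S''$, it then forces the Schur complement $r+S''(Z)-S''(P^{-1})$ to be positive.

**Three operator bounds.** Let $E_i$ integrate out $Y_i$. Write $\psi=\sum_U\psi_U$ for the Hoeffding decomposition of a vector-valued function of the summands. The component $\psi_U$ has degree $|U|$. Multiplication by $Y$ equals $\mathsf L+\mathsf L^*+\Lambda$, where
$$\mathsf L=\sum_iY_iE_i,\qquad\Lambda=\sum_i(1-E_i)Y_i(1-E_i).$$
The operator $\mathsf L$ raises the degree by one, and $\Lambda$ preserves each component. On functions of degree at most $q$, and for $\Gamma\in\mathbb H_d$,
$$\begin{gathered}\|\Lambda\|\le qR,\qquad\|\mathsf L^*\Gamma\mathsf L-S'(\Gamma)\|\le q(v^2+2R^2)\|\Gamma\|,\\\|\mathsf A^*(Z\mathsf L\otimes1)\|\le\sqrt{q+1}\,v^2\|Z\|.\end{gathered}\tag{5.1}$$
The first bound is immediate.

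For the second, expand $\mathsf L^*\Gamma\mathsf L=\sum_{i,j}E_iY_i\Gamma Y_jE_j$. On the component $U$, the terms with $i=j$ give $S'(\Gamma)-\sum_{i\in U}\mathbb E[Y_i\Gamma Y_i]$. This is within $qR^2\|\Gamma\|$ of $S'(\Gamma)$. The other terms have the quadratic form
$$\sum_U\ \sum_{i,j\notin U,\ i\ne j}\mathbb E\langle Y_i\psi_{U\cup\{j\}},\Gamma Y_j\psi_{U\cup\{i\}}\rangle .$$
Condition on the variables in $U$. Add and subtract the terms $i=j$, formed with two independent copies of $Y_i$. Lemma 4 and Cauchy–Schwarz bound the completed sum, and $\|Y_i\|\le R$ bounds the added terms. The form is thus at most
$$(v^2+R^2)\|\Gamma\|\sum_U\sum_{i\notin U}\|\psi_{U\cup\{i\}}\|^2\le q(v^2+R^2)\|\Gamma\|\|\psi\|^2$$
in absolute value.

For the third, $\mathsf A^*(Z\mathsf L\otimes1)\psi=\sum_if_i$, where $f_i=\sum_jA_jZY_iE_i\psi_j$. Each $f_i$ has only components $U\ni i$ with $|U|\le q+1$. Hence $\|\sum f_i\|^2\le(q+1)\sum\|f_i\|^2$. By Jensen's inequality, $\|f_i\|^2\le\mathbb E\|\sum_jA_jZY_i'\psi_j\|^2$, where $Y_i'$ is an independent copy of $Y_i$. Now sum over $i$ and apply Lemma 4.

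**Proof of the claim.** Put
$$\mathbf L=\begin{pmatrix}0&0\\\mathsf A&\mathsf L\otimes1\end{pmatrix},\qquad\boldsymbol\Lambda=0\oplus(\Lambda\otimes1),\qquad\mathbf E=\mathbf L^*\mathbf Z\mathbf L-\mathbf D .$$
As operators on $\mathcal V$-valued functions,
$$\mathbf P(s)=(1-s\mathbf L^*\mathbf Z)\mathbf Z^{-1}(1-s\mathbf Z\mathbf L)-s\boldsymbol\Lambda-s^2\mathbf E .$$
Let $q=\lceil C_1t\rceil$. Define $\mathbf P_q(s)$ by the same formula, with $\mathbf L,\boldsymbol\Lambda,\mathbf E$ compressed to degree at most $q$. It agrees with $\mathbf P(s)$ on functions of degree less than $q$.

If $C_0$ is large in terms of $C_1$, then (5.1) gives $\|\mathbf Z\mathbf L\|\le1/4$ and $2\|\boldsymbol\Lambda\|+4\|\mathbf E\|\le r/8$ for the compressions. Hence $\|\mathbf P_q(s)^{-1}\|\le8/r$ for all complex $s$ with $|s|\le2$.

Define random matrices by $G_{-1}=0$, $G_0=\mathbf Z$ and $G_{l+1}=\mathbf Z(\mathbf YG_l-\mathbf DG_{l-1})$. For a constant vector $x$, the function $G_lx$ has degree at most $l$. For $l\le q$ it is therefore the $l$th Taylor coefficient of $\mathbf P_q(s)^{-1}x$. Since $\dim\mathcal V\le2d^3$, Cauchy's estimate gives
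$$\mathbb E\|G_l\|_F^2\le2d^3(8\cdot2^{-l}/r)^2\qquad(l\le q).$$
Finally,
$$\mathbf P(s)\sum_{l\le q}s^lG_l=1-s^{q+1}(\mathbf YG_q-\mathbf DG_{q-1})+s^{q+2}\mathbf DG_q .$$
We have $\mathbb E\|\mathbf Y\|^2\le4d^2r^2$ and $\|\mathbf D\|\le dr$. So the expected supremum over $s\in[0,1]$ of the distance from the right side to $1$ is at most $Cd^32^{-q}$. For large $C_1$ this is at most $e^{-20t}/2$, and Markov's inequality proves the claim. ∎

### One stage

For $I\subset[n]$, let $Y_I=\sum_{i\in I}Y_i$, and let $S_I$ be its covariance map. Put $\varrho=5400r$.

**Lemma 9.** *Suppose $B+\Xi_{S_I}$ has no spectrum in $[a-\varrho,b+\varrho]$, where $b-a\ge2\varrho$. There is a set $J\subset I$ with the following properties.*

1. *If $\sigma(S_I)<r$, then $J=I$. Otherwise $\sigma(S_{I\setminus J})^2\le(1-\frac1{2000})\sigma(S_I)^2$.*
2. *With probability at least $1-2e^{-20t}$, the operator $B+Y_J+\Xi_{S_{I\setminus J}}$ has no spectrum in $[a+\varrho,b-\varrho]$, and its counting function there equals that of $B+\Xi_{S_I}$.*

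*Proof.* Write $S=S_I$. On $[a-\varrho,b+\varrho]$, let $M(x)=\mathcal E(x-B-\Xi_S)^{-1}$ and
$$P(x)=M(x)^{-1}=x-B-S(M(x)).$$
The matrix $P(x)$ is increasing in $x$ and has constant inertia.

**A priori bound.** Put $Z=M(a)$, $\mathcal T(\Gamma)=S(Z\Gamma Z)$ and $K_\infty=P'(a)$. Then
$$K_\infty=1+S\big(\mathcal E(a-B-\Xi_S)^{-2}\big)=1+\mathcal T(K_\infty).$$
For $0<|s|\le\varrho$ and $y$ in the spectrum, $0<(a+s-y)/(a-y)\le2$. Hence $(P(a+s)-P(a))/s\ge K_\infty/2$. So $P(a)+sK_\infty/2$ lies between $P(a)$ and $P(a+s)$, and is invertible. It follows that $\|K_\infty^{1/2}ZK_\infty^{1/2}\|\le2/\varrho$.

Let $K=\sum_{j\ge0}2^{-j}\mathcal T^j(1)$. Then $1\le K\le K_\infty$ and $\mathcal T(K)=2(K-1)$. In particular, $\hat Z=K^{1/2}ZK^{1/2}$ has norm at most $2/\varrho$.

**Creating a margin.** Put $P_1=P(a)+\varrho K/6$, which lies between $P(a)$ and $P(a+\varrho/3)$. Let $Z_1=P_1^{-1}$ and
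$$\hat Z_1=K^{1/2}Z_1K^{1/2}=\hat Z(1+\varrho\hat Z/6)^{-1}.$$
By functional calculus,
$$\|\hat Z_1\|\le3/\varrho,\qquad\hat Z_1^2\le\tfrac94\hat Z^2,\qquad\hat Z_1\le\hat Z-\tfrac\varrho8\hat Z^2 .$$
Using $\mathcal T(K)=2(K-1)$, we obtain
$$S(Z_1KZ_1)\le\tfrac92K,\qquad B+P_1+S(Z_1)\le a+\tfrac\varrho4-\tfrac\varrho{12}K.\tag{5.2}$$
Reversing signs gives a matrix $Q_1$ between $P(b-\varrho/3)$ and $P(b)$, with the mirror-image properties at $b$. In particular, $P_1\le Q_1$.

**Choosing $J$.** The positive semidefinite matrices $K^{-1/2}S_{\{i\}}(Z_1KZ_1)K^{-1/2}$ have norm at most $9R^2/\varrho^2$. Their sum over $I$ is at most $9/2$. We want their sum over $J$ to be at most $10^{-2}$, and likewise at $b$.

If $\sigma(S)<r$, then $J=I$ works, since the full sum is at most $9\sigma(S)^2/\varrho^2$. Otherwise, put each $i\in I$ into $J$ independently with probability $10^{-3}$. Recall that $R\le r/(C_0t)$. By the matrix Chernoff inequality, each of the two requirements, and property 1, holds with probability greater than $3/4$. Fix a set $J$ satisfying all three.

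**The new certificate.** Apply Lemma 8 to the following data:

* the matrix $\hat Z_1$;
* the summands $K^{-1/2}Y_iK^{-1/2}$ for $i\in J$;
* $S''$ equal to $\frac1{450}$ times the covariance map of $K^{-1/2}Y_{I\setminus J}K^{-1/2}$.

Since $K\ge1$, the congruence does not increase $v$ or $R$. So with probability at least $1-e^{-20t}$, the matrix $P_2=P_1+S_J(Z_1)-Y_J$ has the inertia of $P_1$, and
$$S_{I\setminus J}(P_2^{-1}-Z_1)\le450rK=\varrho K/12 .$$
By (5.2),
$$B+Y_J+P_2+S_{I\setminus J}(P_2^{-1})\le a+\varrho/4 .$$
In the same way, $Q_2=Q_1+S_J(Q_1^{-1})-Y_J$ has the inertia of $Q_1$ and satisfies the corresponding lower bound $b-\varrho/4$. Since $P_1^{-1}\ge Q_1^{-1}$,
$$Q_2-P_2\ge Q_1-P_1-S(P_1^{-1}-Q_1^{-1})\ge b-a-\varrho/2>0.$$
Lemma 7 now gives property 2. ∎

### Conclusion

Start from $B=A_0$, $I=[n]$ and a compact interval disjoint from $\operatorname{sp}X_{\rm free}$. Apply Lemma 9 repeatedly, conditionally on the summands already revealed. Each set $J$ depends only on those summands.

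After at most $4000\log_+(\sigma/r)+2\le2002t$ stages, $I$ is empty and $B=X$. Each stage removes $2\varrho$ from each end of the interval and preserves the counting function on what remains. The total loss at each end is at most $C\varepsilon\log(e+\sigma/\varepsilon)$.

By (2.5), the complement of $\operatorname{sp}X_{\rm free}$ has at most $d+1$ components. For the two unbounded components, long compact intervals suffice, because $\|X\|\le\|A_0\|+nR$. The total failure probability is at most $(d+1)\cdot4004t\,e^{-20t}\le e^{-t}$. This proves Theorem 3. ∎
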